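\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand\FF{{\mathbb F}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand{\Fq}{\FF_{q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hgt}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\remd}{rem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The Adleman--Manders problem over function fields]{Rational points of small height and the Adleman--Manders problem over global function fields}
\author{Claude}
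\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper is concerned with the size of the solutions in Diophantine definitions over a global function field $K$. We prove that every set which is decidable in polynomial time is defined by a polynomial equation having, for each member of the set, exactly one solution in $K$, and that this solution has polynomially bounded height. Consequently, the sets in NP are exactly the sets which are Diophantine with solutions of polynomial height. This solves the function field version of a problem of Adleman and Manders, both for rational and for $S$-integral points. We also identify the functions in \#P with the functions that count rational points in families of polynomially bounded height.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A set of tuples over a ring is called Diophantine if it consists of those parameters $x$ for which a fixed polynomial equation
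\[ F(x,w_1,\ldots,w_n)=0 \]
has a solution $w$. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat70}, every recursively enumerable set is Diophantine over $\NN$. The theorem says little about the number and the size of the solutions. Matiyasevich \cite{Mat77} asked whether the solution can be made unique, and an affirmative answer was given recently (see \cite{Ope26}, \cite{CO26}). Adleman and Manders \cite{AM76} asked in 1976 whether every set in NP has a Diophantine definition with solutions of polynomial length. This is known as the problem ``$\mathrm{D}=\mathrm{NP}$'' (see also \cite{Kno12}).

We study the second question over a global function field $K$, i.e.~a finite extension of $\Fq(t)$. Here the length of an element $x$ is measured by its height $\hgt{x}$, the degree of its pole divisor, and the height of a tuple is the maximum of the heights of its entries.

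Hilbert's tenth problem over these fields is undecidable by work of Pheidas, Videla, Shlapentokh and Eisentr\"ager (see \cite{Phe91}, \cite{Vid94}, \cite{Shl96}, \cite{Eis03}). On the class of Diophantine sets, the closest earlier results are the following.

\begin{thm*}\
\begin{enumerate}
\item (Demeyer, see \cite{Dem07})\\
Every recursively enumerable subset of $\Fq[t]^m$ is Diophantine over $\Fq[t]$.
\item (Pasten and Vidaux, see \cite{PV26}; see also \cite{Exi26})\\
The ring $\Fq[t]$, and hence every recursively enumerable subset of $\Fq(t)^m$, is Diophantine over $\Fq(t)$.
\end{enumerate}
\end{thm*}

These results are qualitative. For instance, the definition of $\Fq[t]$ in \cite[\S 4]{PV26} involves a power $t^{q^s}$ in which $s$ is divisible by all integers up to a bound for the degrees of the poles that have to be excluded. As far as we know, the question of Adleman and Manders was open even over $\Fq[t]$. Our main theorem controls the size and the number of the solutions at the same time, over every global function field.

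\begin{thm} (see Theorem~\ref{thm:main})\\
Let $D\subseteq K^m$ be decidable in polynomial time. There are a polynomial $F$ over $K$ and a constant $c$ such that the equation $F(x,w)=0$ has no solution $w\in K^n$ if $x\notin D$, and exactly one if $x\in D$. This solution satisfies $\hgt{w}\leq (2+\hgt{x})^c$.
\end{thm}

The solution can moreover be taken regular outside any prescribed place. So the same equation works over a given ring of $S$-integers. As a consequence, we obtain the equality $\mathrm{D}=\mathrm{NP}$ over $K$, together with its counting version.

\begin{thm} (see Corollary~\ref{cor:np})
\begin{enumerate}
\item A set $D\subseteq K^m$ is in {\rm NP} if and only if there are $F$ and $c$ such that
\[ D=\bigl\{x \bigm| \exists w\in K^n:\ F(x,w)=0,\ \hgt{w}\leq (2+\hgt{x})^c\bigr\}. \]
\item A function $f:K^m\to\NN$ is in {\rm \#P} if and only if $f(x)$ is the number of solutions in $K^n$ of an equation $F(x,w)=0$ all of whose solutions satisfy such a height bound.
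\end{enumerate}
\end{thm}

The arguments depend on the Frobenius map, and they say nothing about the original question over $\NN$.

The difficult step is to force an unknown in $K$ to be a polynomial of bounded degree, using only small auxiliary unknowns. For this we write $Y=\sum_{d<q}t^d\lambda_d(Y)^q$, and consider linear systems of the shape
\[ Y=u+\sum_{d\leq B}c_d\,\theta^d\lambda_d(Y),\qquad \lambda_d(Y)=0\quad\text{for } d>B, \]
where $u$ is a polynomial and $\theta$ is a Frobenius power of $t$. At the finite places, the first equation allows only simple poles, whereas the second one forbids residues. For suitable $t$ and $q$, all solutions in $K$ turn out to be polynomials in $t$. On a monomial, the sum on the right hand side removes the lowest base-$q$ digit of the exponent and records it at a high position. Four such systems suffice to produce every polynomial of bounded degree in exactly one way.

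\medskip

Section~\ref{sec:basics} fixes the notation and collects the properties of the operators $\lambda_d$. In Section~\ref{sec:frobenius}, we define Frobenius powers by equations with a unique solution. Section~\ref{sec:bounded} treats the linear systems above and the polynomials of bounded degree. The main theorem and its consequences are proved in Section~\ref{sec:computations}.

\section{Notation and basic operators}\label{sec:basics}

\subsection{Heights and codes}\label{subsec:codes}

Let $K$ be a global function field of characteristic $p$ and genus $g$, with full constant field $\Fq$. The height $\hgt{x}$ is the degree of the pole divisor of $x$, and $\hgt{0}=0$. It does not change under constant field extensions, and both $\hgt{x+y}$ and $\hgt{xy}$ are at most $\hgt{x}+\hgt{y}$.

Choose a separating element $t\in K$ and a basis $\beta_1,\ldots,\beta_r$ of $K$ over $\Fq(t)$. The \emph{code} of $x\in K$ is the unique tuple $(a_0,\ldots,a_r)$ of polynomials in $\Fq[t]$ without common factor such that $a_0$ is monic and
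\begin{equation}\label{eq:code}
a_0x=a_1\beta_1+\ldots+a_r\beta_r .
\end{equation}
The coordinates $a_i/a_0$ are traces of fixed multiples of $x$. So the length of the code and $1+\hgt{x}$ bound each other up to constant factors. All notions of complexity refer to these codes. They do not depend on the choices, since one can convert between two encodings in polynomial time by evaluating \eqref{eq:code} with Horner's scheme.

\subsection{Normalization of the field}\label{subsec:normalization}

Let $v$ be a place of $K$. In the proof of the main theorem, we will be free to enlarge the constant field. So we may assume that there is a place $\infty$ of degree one above $v$. Fix an integer $r\geq\max(1,2g)$ which is prime to $p$. By the Riemann--Roch theorem, there is $t\in K$ with pole divisor $r\cdot\infty$. This element is separating, and $[K:\Fq(t)]=r$. After multiplication by a constant, $t$ is an $r$-th power in the completion at $\infty$, which is therefore $\Fq(\!(t^{-1/r})\!)$. Enlarging the constant field once more, we achieve
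\begin{equation}\label{eq:q-large}
q=b^3\quad\text{for a power $b$ of $p$},\qquad q\geq r^2(2b+2)^2 .
\end{equation}
We call $K$ \emph{normalized} if these choices have been made, and we assume this until the end of Section~\ref{sec:bounded}. For a rational function field, one can take $r=1$. The following notation will be used.

\medskip
\noindent\begin{tabular}{p{1.6cm}p{10.2cm}}
$A$ & the polynomial ring $\Fq[t]$,\\
$A_{<N}$ & the polynomials of degree less than $N$,\\
$\deg Y$ & the number $-\ord_\infty(Y)/r$ for $Y\in K$, which extends the degree on $A$,\\
$\cM$ & the $A$-module of all $Y\in K$ such that $Y\,dt$ is regular outside $\infty$,\\
$\gamma$ & a generator of $\Fq^\times$,\\
$\cN$ & the set of all $q^\nu$ with $\nu>0$ and $\gamma^\nu=1$,\\
$I(N)$ & the integers $0\leq i<N$ all of whose base-$q$ digits are less than $b$.
\end{tabular}
\medskip

The differential $dt$ has a pole of order $r+1$ at $\infty$ and no other pole. If $0\neq Y\in\cM$, then $\ord_\infty(Y\,dt)\leq 2g-2$, and hence
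\begin{equation}\label{eq:lower-degree}
\deg Y\geq-\frac{2g-1+r}{r}>-2 .
\end{equation}

\subsection{Digit operators}

As $t$ is separating, $1,t,\ldots,t^{q-1}$ is a basis of $K$ over $K^q$.

\begin{defn} (cf.~\cite{Chr79})\\
The operators $\lambda_0,\ldots,\lambda_{q-1}$ on $K$ are defined by
\begin{equation}\label{eq:lambda}
Y=\sum_{d=0}^{q-1}t^d\lambda_d(Y)^q .
\end{equation}
\end{defn}

These operators are $\Fq$-linear and satisfy $\lambda_d(f^qY)=f\lambda_d(Y)$. They can be computed termwise on the expansion $Y=\sum_\alpha y_\alpha t^\alpha$ at $\infty$, whose exponents lie in $\frac1r\ZZ\subset\ZZ_p$. Namely,
\begin{equation}\label{eq:lambda-monomial}
\lambda_d(t^\alpha)=\begin{cases} t^{(\alpha-d)/q}&\text{if }\alpha\equiv d \bmod q\ZZ_p,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
In particular, $\lambda_d(A)\subseteq A$ and $\deg\lambda_d(Y)\leq(\deg Y)/q$.

At the other places, we use the Cartier operator (see \cite[\S 10]{Ser58}). Let $\cC$ be its $e$-th iterate, where $q=p^e$. Then
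\[ \lambda_d(Y)\,dt=\cC\bigl(t^{q-1-d}\,Y\,dt\bigr), \]
and at a place with uniformizer $\pi$, with coefficients $a_n$ in the residue field, one has
\begin{equation}\label{eq:cartier}
\cC\Bigl(\sum_n a_n\pi^n\,\frac{d\pi}{\pi}\Bigr)=\sum_n a_{qn}^{1/q}\,\pi^n\,\frac{d\pi}{\pi}.
\end{equation}
So $\cC$ preserves regularity, preserves simple poles, and strictly lowers the order of a pole of order at least two. It follows that $\lambda_d(\cM)\subseteq\cM$.

\subsection{Tight sets}

\begin{defn}
A set $D\subseteq K^m$ is \emph{tight} if there are a constant $c$ and a finite system of polynomial equations over $K$ in parameters $x$ and unknowns $w$ such that
\begin{enumerate}
\item for $x\notin D$, there is no solution $w\in K^n$,
\item for $x\in D$, there is exactly one solution $w\in K^n$, and this solution lies in $A^n$ and satisfies $\hgt{w}\leq(2+\hgt{x})^c$.
\end{enumerate}
\end{defn}

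\begin{rem}
Finite intersections of tight sets, and preimages of tight sets under polynomial maps, are tight. A tight set also stays tight if we forget coordinates which lie in $A$, are determined by the remaining coordinates, and have height polynomially bounded in terms of them. We use these rules without further mention.

We also allow the operators $\lambda_d$ in our equations. This means that we add $q$ unknowns for the elements $\lambda_d(Y)$, together with Equation~\eqref{eq:lambda}, which determines them.
\end{rem}

\section{Frobenius powers}\label{sec:frobenius}

The idea of defining Frobenius powers by Artin--Schreier equations is due to Pheidas \cite{Phe91}, and was extended to other function fields in \cite{Vid94}, \cite{Shl96} and \cite{Eis03}. We need a variant with a unique solution, and obtain it by using the map $\varphi(y)=y^q-\gamma y$. This map is injective on $K$, because a solution of $y^{q-1}=\gamma$ would lie in $\Fq^\times$, whereas $\gamma\neq1$.

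\begin{lem}\label{lem:orbit}
Let $X\in A$ with $dX=dt$, and let $Y\in K$. The system
\begin{equation}\label{eq:orbit}
(X-c)\bigl(w_c^q-\gamma(Y-c)^{q-1}w_c\bigr)=(X-Y)(Y-c)^{q-1}\qquad(c\in\Fq)
\end{equation}
is solvable in $K$ if and only if $Y=X^N$ for some $N\in\cN\cup\{1\}$. In this case the solution is unique, and it consists of polynomials of degree less than $\deg Y$.
\end{lem}

\begin{proof}
For $Y\neq c$, the equation with index $c$ is equivalent to
\begin{equation}\label{eq:orbit-fraction}
\frac{1}{Y-c}-\frac{1}{X-c}=\varphi\Bigl(\frac{w_c}{Y-c}\Bigr).
\end{equation}
If $Y=X^{q^\nu}$ and $\gamma^\nu=1$, it is solved by $w_c=\sum_{i<\nu}\gamma^{\nu-1-i}(X-c)^{q^\nu-q^i}$. This solution is unique, since $\varphi$ is injective.

Now assume that the system is solvable. We count zeros and poles over $\overline{\FF}_q$, and use that every pole of an element of $\varphi(K)$ has order divisible by $q$. Call $c\in\Fq$ \emph{good} if $X-c$ has only simple zeros. A multiple zero of $X-c$ is one of the $2g+r-1$ zeros of $dt$. By \eqref{eq:q-large}, the number $n$ of good elements is therefore larger than $2g+4$.

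The element $Y$ is not constant, as otherwise the left hand side of \eqref{eq:orbit-fraction} would have a simple pole for every good $c\neq Y$. Write $Y=Z^{q^\nu}$ with $Z\notin K^q$. Since $y^q\equiv\gamma y$ modulo $\varphi(K)$, we get
\begin{equation}\label{eq:orbit-reduced}
\frac{\gamma^\nu}{Z-c}-\frac{1}{X-c}\in\varphi(K).
\end{equation}
For good $c$, this has two consequences. First, every zero of $X-c$ is a zero of $Z-c$, so that $\hgt{X}\leq\hgt{Z}$. Second, every zero of $Z-c$ either has order divisible by $q$, or is simple and is a zero of $X-c$.

Write $Z=Z_0^{p^j}$ with $dZ_0\neq0$ and $p^j<q$. The differential $dZ_0$ has at most $2g-2+2\hgt{Z_0}$ zeros. If $Z_0$ minus a constant has a zero of order $k$ with $p\mid k$, then $dZ_0$ vanishes there to order at least $k$.

If $j>0$, then for good $c$ all zeros of $Z_0-c^{1/p^j}$ have order divisible by $p$. This gives $n\hgt{Z_0}\leq2g-2+2\hgt{Z_0}$, which is impossible. So $j=0$. If $Z\neq X$, then the simple zeros of the $Z-c$ for good $c$ are zeros of $Z-X$, and we obtain
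\[ n\hgt{Z}\leq\hgt{Z-X}+2g-2+2\hgt{Z}\leq(2g+4)\hgt{Z}, \]
which is impossible as well. Hence $Z=X$, and \eqref{eq:orbit-reduced} forces $\gamma^\nu=1$.
\end{proof}

\begin{cor}\label{cor:frobenius}\
\begin{enumerate}
\item\label{item:power} There is a system in parameters $T,x,y$ with the following property. If $T=t^N$ with $N\in\cN$, and $x,y\in A$, then the system is solvable if and only if $y=x^N$. The solution is unique, lies in $A$, and has height $O(N+\hgt{y})$.
\item For each fixed $j\geq1$, the set $\{(t^N,t^{N^2},\ldots,t^{N^j})\mid N\in\cN\}$ is tight.
\end{enumerate}
\end{cor}

\begin{proof}
For the first part, take \eqref{eq:orbit} with $X=t+(tx)^p$ and $Y=T+(Ty)^p$. The $t$-adic orders of $X$ and $Y$ are $1$ and $N$. So $Y$ is a power of $X$ only if $Y=X^N$, and this equation means $y=x^N$.

For the second part, call the coordinates $T_1,\ldots,T_j$. Impose \eqref{eq:orbit} with $X=t$ and $Y=T_i$ for each $i$, and exclude $T_1=t$ by requiring that $T_1$ is a $q$-th power. Then all $T_i$ lie in $A$, and $T_1=t^N$ with $N\in\cN$. The conditions $T_{i+1}=T_i^N$ are now expressed by the first part.
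\end{proof}

Given $t^N$, we may therefore use the monomials $t^{N^j}$, as well as their $q$-th roots, as coefficients in our systems.

\section{Polynomials of bounded degree}\label{sec:bounded}

The aim of this section is the following theorem, on which everything else rests.

\begin{thm}\label{thm:bounded}
The set $\{(t^N,x)\mid N\in\cN,\ x\in A_{<N}\}\subseteq K^2$ is tight.
\end{thm}

We first show that the linear systems from the introduction have only polynomial solutions.

\begin{prop}\label{prop:rigid}
Put $B=2b$. Let $\theta=t^P$ for a power $P$ of $p$, let $u\in A$, and let $c_0,\ldots,c_B\in\Fq$. If $Y\in K$ satisfies
\begin{equation}\label{eq:rigid}
Y=u+\sum_{d=0}^{B}c_d\,\theta^d\lambda_d(Y),\qquad\lambda_d(Y)=0\quad\text{for all } d>B,
\end{equation}
then $Y\in A$.
\end{prop}

\begin{proof}
\emph{Step 1: We have $Y\in\cM$.} Assume that $Y\,dt$ has a pole of order $k\geq1$ at a place other than $\infty$. If $k\geq2$, then by \eqref{eq:cartier} all $\lambda_d(Y)\,dt$ have smaller pole order there, which contradicts the first equation. If $k=1$, then $\lambda_{q-1}(Y)\,dt=\cC(Y\,dt)$ has a simple pole. This contradicts the second equation, as $q-1>B$.

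\medskip

\emph{Step 2: Removal of the integral exponents.} The place $\infty$ is totally ramified over $\Fq(t)$. So the map $\frac1r\Tr_{K/\Fq(t)}$ acts on expansions at $\infty$ by deleting the terms whose exponent is not in $\ZZ$. It is $A$-linear, and it commutes with all $\lambda_d$ by \eqref{eq:lambda-monomial}. Hence $Y_0=\frac1r\Tr(Y)$ is a solution of \eqref{eq:rigid} in $\Fq(t)$, and the argument of Step~1 in that field shows $Y_0\in A$.

Replacing $Y$ by $Y-Y_0$, we may assume that $u=0$ and that no exponent of $Y$ is an integer. We have to show $Y=0$. Suppose that $Y\neq0$, and let $\alpha=\deg Y$.

\medskip

\emph{Step 3: The exponent $\alpha$ is an integer.} The first equation gives $\alpha\leq BP+\alpha/q$, i.e.~$\alpha\leq BPq/(q-1)$. Write $P=sq^{k-1}$ with $k\geq1$ and $1\leq s<q$. Applying the first equation $k$ times, we obtain
\begin{equation}\label{eq:iterated}
Y=\sum_{0\leq d_0,\ldots,d_{k-1}\leq B}c_{d_0}\cdots c_{d_{k-1}}\;t^{s(d_0+d_1q+\ldots+d_{k-1}q^{k-1})}\;\lambda_{d_{k-1}}\cdots\lambda_{d_0}(Y).
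\end{equation}
The elements $\lambda_{d_{k-1}}\cdots\lambda_{d_0}(Y)$ lie in $\cM$, and their degrees are at most $\alpha/q^k\leq Bs/(q-1)\leq B$.

We claim that there are a divisor $\sigma$ of $q$ and a number $H\geq B$ with $r(H+2)\leq\sigma$, such that
\begin{equation}\label{eq:blocks}
Y=\sum_{n\geq0}t^{\sigma n}U_n\qquad\text{with } U_n\in\cM,\quad\deg U_n\leq H,
\end{equation}
the sum being finite. If $s\geq r(B+2)$, then \eqref{eq:iterated} is such a representation with $\sigma=s$ and $H=B$. Otherwise $s+1\leq r(B+2)$, and we carry out the summation over $d_0$ first. This yields \eqref{eq:blocks} with $\sigma=q$ and $H=B(s+1)$, and by \eqref{eq:q-large},
\[ r(H+2)\leq r\bigl(rB(B+2)+2\bigr)\leq r^2(B+2)^2\leq q. \]

By \eqref{eq:lower-degree}, each non-zero $U_n$ has its degree in the interval $(-2,H]$, whose length is at most $\sigma$. So the non-zero terms in \eqref{eq:blocks} have distinct degrees, and
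\[ \alpha=\sigma n+\varepsilon\qquad\text{for some } n\in\ZZ \text{ and } -2<\varepsilon\leq H. \]
On the other hand, let $0\leq d<q$ be given by $\alpha\equiv d\bmod q\ZZ_p$. Then $\lambda_d(Y)\neq0$ by \eqref{eq:lambda-monomial}, and so $d\leq B$. The integer $r(\varepsilon-d)$ is divisible by $\sigma$, and its absolute value is less than $r(H+2)\leq\sigma$. Hence $\varepsilon=d$ and $\alpha\in\ZZ$, contrary to the assumption of Step~2.
\end{proof}

\begin{rem}
With all $q$ digits allowed, one has
\[ \sum_{d=0}^{q-1}\theta^d\lambda_d(Y)=\lambda_{q-1}\bigl((\theta^q-t)^{q-1}Y\bigr). \]
Operators of this kind underlie Niederreiter's factorization algorithm \cite{Nie93}. Their fixed points in $K$ correspond to logarithmic differentials, and can have poles anywhere. It is the restriction of the digits which removes these poles.
\end{rem}

For determining the polynomial solutions, we use the following observation.

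\begin{rem}\label{rem:permute}
Let $R$ be an $\Fq$-linear operator on $A$ which sends each monomial to a scalar multiple of a monomial, possibly to zero. If $R(Y)=Y$, then the finite set of exponents of $Y$ is contained in its image under the induced partial map on exponents. So this map permutes the exponents of $Y$, and $R$ permutes the terms of $Y$.
\end{rem}

The first application produces the polynomials whose exponents have small digits. For $L\in\cN$, let $\mathcal Z(L)$ be the $\Fq$-span of the monomials $t^i$ with $i\in I(L)$.

\begin{lem}\label{lem:small-digits}
The set $\{(t^L,z)\mid L\in\cN,\ z\in\mathcal Z(L)\}$ is tight.
\end{lem}

\begin{proof}
Let $L=q^\ell$ and $\theta=t^L$. For $\mu\in\{b,b+1\}$, put
\[ R_\mu=\theta^\mu\lambda_\mu+\gamma\sum_{d<b}\theta^d\lambda_d , \]
and consider the system in the unknown $Y_\mu$ given by
\begin{equation}\label{eq:loop}
Y_\mu=R_\mu(Y_\mu),\qquad\lambda_\mu(Y_\mu)=z,\qquad\lambda_d(Y_\mu)=0\quad\text{for } d\geq b,\ d\neq\mu .
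\end{equation}
We impose it for both values of $\mu$.

By Proposition~\ref{prop:rigid}, a solution $Y_\mu$ is a polynomial. On exponents, $R_\mu$ acts by $d+qn\mapsto n+dL$, where $d<b$ or $d=\mu$. This map strictly lowers the exponents $\geq qL$, and it rotates the $\ell+1$ digits of an exponent $<qL$. By Remark~\ref{rem:permute}, the exponents of $Y_\mu$ are therefore words of length $\ell+1$ in the digits $0,\ldots,b-1,\mu$, and their set is stable under rotation.

If such a word did not contain $\mu$, then $R_\mu^{\ell+1}$ would multiply the corresponding term by $\gamma^{\ell+1}=\gamma\neq1$. So each word has a rotation with lowest digit $\mu$. Hence $z=0$ implies $Y_\mu=0$, and by linearity \eqref{eq:loop} has at most one solution. We also see that $z\in A_{<L}$, and that the digits of its exponents lie in $\{0,\ldots,b-1,\mu\}$. As this holds for both $\mu$, we get $z\in\mathcal Z(L)$.

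Conversely, let $z\in\mathcal Z(L)$. The exponents of $t^\mu z^q$ contain the digit $\mu$ exactly once, namely in the lowest position. So $R_\mu^{\ell+1}$ acts on this polynomial as multiplication by $\gamma^\ell=1$, and
\[ Y_\mu=\sum_{k=0}^{\ell}R_\mu^k(t^\mu z^q)\in A_{<qL} \]
solves \eqref{eq:loop}.
\end{proof}

The second application assembles arbitrary digits from small ones. The point is that the large digits are only written, and never read.

\begin{lem}\label{lem:pass}
Let $N\in\cN$, $\beta\in\{bN,b^2\}$ and $\theta=t^{\beta N/q}$. Let $\Phi_\beta$ be the $\Fq$-linear map given by
\[ \Phi_\beta(t^{i+Nj})=t^{\beta i+j}\qquad(i\in I(N),\ j\geq0), \]
and let $u$ be a polynomial in its domain. Then the system
\begin{equation}\label{eq:pass}
W=t^{bN/q}u+\gamma\sum_{d<b}\theta^d\lambda_d(W),\qquad\lambda_d(W)=0\quad\text{for } d\geq2b
\end{equation}
has exactly one solution $W\in K$. It is a polynomial of degree $O(N^2+\hgt{u})$, and
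\begin{equation}\label{eq:output}
\Phi_\beta(u)=\gamma\sum_{d<b}\theta^d\lambda_{b+d}(W).
\end{equation}
\end{lem}

\begin{proof}
Let $N=q^\nu$ and $R=\gamma\sum_{d<b}\theta^d\lambda_d$. For the existence, we may assume $u=t^{i+Nj}$. Let $i_0,\ldots,i_{\nu-1}$ be the digits of $i$. Then $i'=i+bN/q$ has the digits $i_0,\ldots,i_{\nu-2},i_{\nu-1}+b$. By induction on $k$,
\[ R^k(t^{i'+Nj})=\gamma^k\,t^{\lfloor i'/q^k\rfloor+q^{\nu-k}\left(j+\beta\,(i\bmod q^k)\right)}\qquad(0\leq k<\nu). \]
The lowest digit of this exponent is $i_k<b$ for $k<\nu-1$, and it is $i_{\nu-1}+b$ for $k=\nu-1$. So $R^\nu(t^{i'+Nj})=0$, and $W=\sum_{k<\nu}R^k(t^{i'+Nj})$ solves \eqref{eq:pass}. Only the last summand contributes to the right hand side of \eqref{eq:output}, and it gives $\gamma^\nu t^{j+\beta i}=\Phi_\beta(u)$.

The difference $V$ of two solutions is a polynomial by Proposition~\ref{prop:rigid}, and it satisfies $V=R(V)$. Write $\beta N/q=b^hq^a$ with $h\in\{1,2\}$ and $a\geq0$. On exponents, $R$ acts by $d+qn\mapsto n+b^hd\,q^a$, where $d<b$. This map strictly lowers the exponents $\geq q^{a+1}$. For a smaller exponent, it removes the lowest digit $d$ and appends $b^hd$ as the digit in position $a$.

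By Remark~\ref{rem:permute}, every exponent of $V$ is periodic under this map. So it is less than $q^{a+1}$, and each of its digits has been appended at some step and will be removed at a later one. Each digit is thus divisible by $b$ and less than $b$. Hence $V$ is constant, and $V=\gamma V$ gives $V=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:bounded}]
The space $\mathcal Z(N^3)$ has the basis $t^{i_1+Ni_2+N^2i_0}$ with $i_0,i_1,i_2\in I(N)$, and we have
\[ t^{i_1+Ni_2+N^2i_0}\ \overset{\Phi_{bN}}{\longmapsto}\ t^{i_2+N(i_0+bi_1)}\ \overset{\Phi_{b^2}}{\longmapsto}\ t^{i_0+bi_1+b^2i_2}. \]
Since $q=b^3$, every base-$q$ digit is uniquely of the form $d_0+bd_1+b^2d_2$ with $0\leq d_0,d_1,d_2<b$. So $\Phi_{b^2}\circ\Phi_{bN}$ is a bijection from $\mathcal Z(N^3)$ onto $A_{<N}$.

We define the required powers of $t$ by Corollary~\ref{cor:frobenius}, introduce unknowns $z$ and $z'$, and impose
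\[ z\in\mathcal Z(N^3),\qquad z'=\Phi_{bN}(z),\qquad x=\Phi_{b^2}(z') \]
by means of Lemma~\ref{lem:small-digits} and Equations \eqref{eq:pass} and \eqref{eq:output}. This system is solvable if and only if $x\in A_{<N}$. Its solution is unique, and consists of polynomials of degree $N^{O(1)}$.
\end{proof}

\section{Computations as rational points}\label{sec:computations}

We now come to the main result. In its statement, $K$ need not be normalized.

\begin{thm}\label{thm:main}
Let $K$ be a global function field, let $v$ be a place of $K$, and let $D\subseteq K^m$ be decidable in polynomial time. Then there are $F\in K[x_1,\ldots,x_m,w_1,\ldots,w_n]$ and a constant $c$ such that for $x\in K^m$, the equation $F(x,w)=0$ has
\begin{enumerate}
\item no solution $w\in K^n$ if $x\notin D$,
\item exactly one solution $w\in K^n$ if $x\in D$.
\end{enumerate}
In the second case, $w$ is regular outside $v$ and satisfies $\hgt{w}\leq(2+\hgt{x})^c$.
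\end{thm}

The proof writes a whole computation into the coefficients of a few polynomials, and checks it with a coefficientwise product. Over $\NN$, the corresponding use of digitwise operations is classical (cf.~\cite{AM76}, \cite{JM84}). In the next two statements, $K$ is still normalized.

For $f_1=\sum a_it^i$ and $f_2=\sum a_i't^i$, let $f_1\odot f_2=\sum a_ia_i't^i$ be the Hadamard product.

\begin{lem}\label{lem:hadamard}
The set $\{(t^N,f_1,f_2,f_1\odot f_2)\mid N\in\cN,\ f_1,f_2\in A_{<N}\}$ is tight.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:bounded} and Corollary~\ref{cor:frobenius}, we can restrict an unknown to $A_{<N^j}$ for any fixed $j$. So for polynomials of degree $N^{O(1)}$, the following two operations have tight graphs when $t^N$ is given. The first is $f\mapsto f^{N^j}=f(t^{N^j})$, by Corollary~\ref{cor:frobenius}\,\eqref{item:power}. The second is the remainder $\remd(f,h)$ modulo a polynomial $h$ of degree $N^j$. It is given by $f=hw+w'$ with $w'\in A_{<N^j}$ and $w\in A_{<N^{j'}}$ for a large fixed $j'$.

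Let $S=N^2$. Since $f_2^{S^2}=f_2(t^{S^2})$, we have
\[ G:=f_1\cdot\remd\bigl(f_2^{S^2},\,t^{S^2}-t^{S-1}\bigr)=f_1(t)\,f_2(t^{S-1})=\sum_{i,j<N}a_ia_j'\,t^{i-j+Sj}. \]
This polynomial has degree less than $S^2$, and $i-j+Sj$ is divisible by $S$ if and only if $i=j$. For $0\leq k,l<S$, the $S$-th power of $t^{k+Sl}$ is congruent to $t^{l+Sk}$ modulo $t^{S^2}-t$. A further reduction modulo $t^S$ keeps exactly the terms with $k=0$. Hence
\[ f_1\odot f_2=\remd\Bigl(\remd\bigl(G^S,\,t^{S^2}-t\bigr),\,t^S\Bigr). \qedhere \]
\end{proof}

\begin{prop}\label{prop:polynomial-case}
If $D\subseteq A^m$ is decidable in polynomial time, then $D$ is a tight subset of $K^m$.
\end{prop}

\begin{proof}
We use a deterministic Turing machine with one tape, whose cells are numbered $0,1,2,\ldots$, and whose head never tries to move to the left of cell $0$. Its input consists of $N\in\cN$ and $x\in(A_{<N})^m$. Cell $i$ holds the coefficients of $t^i$ in $x_1,\ldots,x_m$, and cell $N$ holds an end marker. The machine accepts if and only if $x\in D$ and $N$ is the least element of $\cN$ exceeding all $\deg x_i$. We adopt the convention that on acceptance the tape is erased and the head disappears, whereas on rejection the head stays in one cell forever. For a suitable fixed $j$ and $M=N^j$, this final configuration is reached in fewer than $M$ steps, and only the first $M-2$ cells are used.

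The content of a cell is a tape symbol, together with the state if the head is there. For some $k$, we identify the contents with distinct vectors in $\Fq^k$. We do this in such a way that a blank cell without head corresponds to $0$, and that the initial configuration is the coefficient sequence of
\[ J=(x_1,\ldots,x_m,\,t^N,\,1,\,0,\ldots,0)\in A^k . \]
The next content of a cell is a function $\rho:(\Fq^k)^3\to\Fq^k$ of its left neighbor, the cell itself, and its right neighbor. A neighbor matters only if it carries the head and the head moves onto the cell. As $\rho(0,0,0)=0$, the function $\rho$ is given by polynomials over $\Fq$ without constant term. So its coefficientwise extension $\rho^\odot$ to power series is an $\Fq$-linear combination of Hadamard products.

Consider the equation
\begin{equation}\label{eq:tableau}
C=J+t^{M-1}\rho^\odot(t^2C,\,tC,\,C)
\end{equation}
for $C=\sum_nC_nt^n\in\Fq[\![t]\!]^k$. It says that $C_0,\ldots,C_{M-1}$ is the initial configuration, and that $C_{n+M}=\rho(C_{n-1},C_n,C_{n+1})$ for $n\geq0$, where $C_{-1}=0$. So it has exactly one solution. The head never crosses the border between two consecutive blocks of length $M$. Hence in this solution, $C_{M\tau+i}$ is the content of cell $i$ at time $\tau$, for $0\leq i<M$. It follows that $C\in(A_{<M^2})^k$ if the machine accepts, and that $C$ is not a tuple of polynomials if the machine rejects.

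We now take unknowns $T$ and $C$, and impose
\[ T=t^N\ \text{for some } N\in\cN,\qquad x\in(A_{<N})^m,\qquad C\in(A_{<M^2})^k, \]
as well as \eqref{eq:tableau}. These conditions define a tight set of triples $(x,T,C)$, by Corollary~\ref{cor:frobenius}, Theorem~\ref{thm:bounded}, and Lemma~\ref{lem:hadamard} with $M^3$ in place of $N$. They can be satisfied if and only if $x\in D$. In that case $N$ and $C$ are unique, and $N\leq q^{q-1}(1+\hgt{x})$. So we may forget $T$ and $C$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
It is enough to find a finite system of equations with the required properties. Indeed, if $\delta\in K$ is not a square, then $F_1^2-\delta F_2^2=0$ is equivalent to $F_1=F_2=0$.

First assume that $K$ is normalized. We use the codes of Section~\ref{subsec:codes} with respect to $t$. The codes of the members of $D$ form a subset of $A^{m(r+1)}$ which is decidable in polynomial time, and hence tight by Proposition~\ref{prop:polynomial-case}. We take their entries as further unknowns, and add Equation~\eqref{eq:code} for each coordinate of $x$. As the code is unique and has height $O(1+\hgt{x})$, the set $D$ is tight.

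In general, choose a finite extension $E$ of the constant field such that $KE$ is normalized, with $\infty$ above $v$. The set $D$ is decidable in polynomial time as a subset of $(KE)^m$, so it is tight there. A basis of $E$ over the constant field of $K$ is also a basis of $KE$ over $K$. Writing the unknowns and the equations in this basis, we get a system over $K$ with the same number of solutions. Each coordinate of an element $w\in E[t]$ has the form $\Tr_{KE/K}(\omega w)$ with $\omega\in E$. So it is regular outside $v$, and its height is at most $[KE:K]\cdot\hgt{w}$.
\end{proof}

The theorem applies in particular to the set of pairs consisting of an input and a computation on it.

\begin{cor}\label{cor:machines}
For every nondeterministic Turing machine with inputs in $K^m$, there are a polynomial $F$ over $K$ and a constant $c$ with the following property. For each $x\in K^m$, the solutions $w\in K^n$ of $F(x,w)=0$ are in bijection with the accepting computations on $x$, and a computation with $\tau$ steps corresponds to a solution with $\hgt{w}\leq(2+\hgt{x}+\tau)^c$.
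\end{cor}

\begin{proof}
We record the transition used in each step by a block of bits of fixed length. So a computation with $\tau$ steps is described by a string $\epsilon_0,\ldots,\epsilon_{l-1}$ with $\tau\leq l=O(\tau)$. We represent it by $y=t^l+\sum_{i<l}\epsilon_it^i$, where $t$ is a separating element of $K$. The set of all $(x,y)$ such that $y$ represents an accepting computation on $x$ is decidable in polynomial time. Apply Theorem~\ref{thm:main} to this set, and regard $y$ as one of the unknowns.
\end{proof}

\begin{cor}\label{cor:np}
Let $K$ be a global function field.
\begin{enumerate}
\item A set $D\subseteq K^m$ is in {\rm NP} if and only if there are $F$ and $c$ such that
\[ D=\bigl\{x \bigm| \exists w\in K^n:\ F(x,w)=0,\ \hgt{w}\leq(2+\hgt{x})^c\bigr\}. \]
One can choose $F$ such that all solutions satisfy the height bound.
\item A function $f:K^m\to\NN$ is in {\rm \#P} if and only if there are $F$ and $c$ such that for every $x$, the equation $F(x,w)=0$ has exactly $f(x)$ solutions in $K^n$, and all of them satisfy $\hgt{w}\leq(2+\hgt{x})^c$.
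\end{enumerate}
\end{cor}

\begin{proof}
The equations are obtained from Corollary~\ref{cor:machines}, applied to a machine with polynomial running time. Conversely, a tuple $w$ of polynomial height has a unique code of polynomial length, and both $F(x,w)=0$ and the height bound can be checked in polynomial time.
\end{proof}

\begin{rem}
Let $S$ be a finite non-empty set of places of $K$. Taking $v\in S$ and clearing the denominators of $F$, we see that Theorem~\ref{thm:main} and both corollaries also hold over the ring of $S$-integers. This ring is itself decidable in polynomial time. So it has a Diophantine definition over $K$ with a unique solution of polynomial height. For a deterministic machine without time bound, Corollary~\ref{cor:machines} gives the function field counterpart of the single-fold theorem of \cite{Ope26}, with a solution whose height is polynomial in the height of the input and the running time.
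\end{rem}

\begin{thebibliography}{Dem07}

\bibitem[AM76]{AM76}
Leonard Adleman and Kenneth Manders.
\newblock Diophantine complexity.
\newblock In {\em 17th Annual Symposium on Foundations of Computer Science}, pages 81--88. IEEE, 1976.

\bibitem[Chr79]{Chr79}
Gilles Christol.
\newblock Ensembles presque p\'eriodiques $k$-reconnaissables.
\newblock {\em Theoret. Comput. Sci.}, 9:141--145, 1979.

\bibitem[CO26]{CO26}
Domenico Cantone and Eugenio~G. Omodeo.
\newblock On the proof of the {D}iophantine singlefold-ness conjecture: canonical height quotients and exact witness transfer.
\newblock Preprint, arXiv:2611.38234, 2026.

\bibitem[Dem07]{Dem07}
Jeroen Demeyer.
\newblock Recursively enumerable sets of polynomials over a finite field are {D}iophantine.
\newblock {\em Invent. Math.}, 170:655--670, 2007.

\bibitem[Eis03]{Eis03}
Kirsten Eisentr\"ager.
\newblock Hilbert's tenth problem for algebraic function fields of characteristic 2.
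\newblock {\em Pacific J. Math.}, 210:261--281, 2003.

\bibitem[Exi26]{Exi26}
Existential definability in $\FF_p(t)$.
\newblock Preprint, arXiv:2612.11560, 2026.

\bibitem[JM84]{JM84}
James~P. Jones and Yuri Matiyasevich.
\newblock Register machine proof of the theorem on exponential {D}iophantine representation of enumerable sets.
\newblock {\em J. Symbolic Logic}, 49:818--829, 1984.

\bibitem[Kno12]{Kno12}
A.~A. Knop.
\newblock Diophantine hierarchy.
\newblock {\em Zap. Nauchn. Sem. POMI}, 399:109--127, 2012.

\bibitem[Mat70]{Mat70}
Yuri Matiyasevich.
\newblock Enumerable sets are {D}iophantine.
\newblock {\em Dokl. Akad. Nauk SSSR}, 191:279--282, 1970.

\bibitem[Mat77]{Mat77}
Yuri Matiyasevich.
\newblock Existence of noneffectivizable estimates in the theory of exponential {D}iophantine equations.
\newblock {\em J. Soviet Math.}, 8:299--311, 1977.

\bibitem[Nie93]{Nie93}
Harald Niederreiter.
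\newblock A new efficient factorization algorithm for polynomials over small finite fields.
\newblock {\em Appl. Algebra Engrg. Comm. Comput.}, 4:81--87, 1993.

\bibitem[Ope26]{Ope26}
OpenAI.
\newblock Single-fold {D}iophantine representations.
\newblock Preprint available at github.com/openai/math, September 2026.

\bibitem[Phe91]{Phe91}
Thanases Pheidas.
\newblock Hilbert's tenth problem for fields of rational functions over finite fields.
\newblock {\em Invent. Math.}, 103:1--8, 1991.

\bibitem[PV26]{PV26}
Hector Pasten and Xavier Vidaux.
\newblock Diophantine sets over global function fields.
\newblock Preprint, arXiv:2611.31218, 2026.

\bibitem[Ser58]{Ser58}
Jean-Pierre Serre.
\newblock Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$.
\newblock In {\em Symposium internacional de topolog\'ia algebraica}, pages 24--53. Mexico City, 1958.

\bibitem[Shl96]{Shl96}
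Alexandra Shlapentokh.
\newblock Diophantine undecidability over algebraic function fields over finite fields of constants.
\newblock {\em J. Number Theory}, 58:317--342, 1996.

\bibitem[Vid94]{Vid94}
Carlos~R. Videla.
\newblock Hilbert's tenth problem for rational function fields in characteristic 2.
\newblock {\em Proc. Amer. Math. Soc.}, 120:249--253, 1994.

\end{thebibliography}

\end{document}
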